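\documentclass[11pt]{article}

\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\ceil}[1]{\lceil#1\rceil}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Del}{Del}

\begin{document}

\title{Polynomial time decodable codes for qubit deletions\\ up to the no-cloning bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
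A quantum deletion removes a qubit from a sequence and leaves no record of its position. No-cloning forbids quantum communication once half of the qubits are deleted, and codes of positive rate were known only for deletion fractions bounded away from $1/2$. We show that the threshold is exactly $1/2$. For every $\eps>0$ we give explicit qubit codes, with polynomial time encoding and decoding and exponentially small error, that correct a $1/2-\eps$ fraction of deletions. The rate is $\Omega(\eps^2/\log(1/\eps))$ for independent deletions and $\eps^{O(1)}$ for an arbitrary set of deleted positions.
\end{abstract}

\section{Introduction}

This paper asks how many deletions a quantum code of positive rate can survive. The \emph{qubit deletion channel} (QDC$_p$) traces out each of $N$ transmitted qubits independently with probability $p$ and delivers the others in their original order. The receiver can count the qubits that arrive, but is not told which ones they are. In the \emph{worst-case} version, the deleted positions form an arbitrary unknown set of size at most $pN$. This is the usual definition of a quantum deletion error (see, e.g., \cite[Definition IV.2]{AAB25}). We call a code \emph{efficient} if it has encoding and decoding circuits of size $\poly(N)$, and \emph{explicit} if a deterministic classical algorithm writes these circuits down in time $\poly(N)$.

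If the receiver is told the missing positions, the QDC$_p$ becomes the quantum erasure channel. Bennett, DiVincenzo, and Smolin \cite{BDS97} showed that its quantum capacity is $\max(0,1-2p)$. The quantum capacity $Q(p)$ of the QDC$_p$ is therefore zero for $p\ge1/2$. For classical bits, hiding the positions does not move the threshold: the binary deletion channel has positive capacity for all $p<1$ \cite{MD06}, and Guruswami and Li \cite{GL19} gave explicit efficient codes in this whole range. The classical schemes repeat each bit many times and then read the received word to find their place in it. A quantum code can neither copy its data nor read it. Scala and Lupo \cite{SL26} recently pointed out that the capacity theorem for erasures gives no achievability statement when losses are unflagged.

Quantum codes for a constant fraction of deletions go back to Leahy, Touchette, and Yao \cite{LTY19}. On qubits, they efficiently convert a $\delta$ fraction of insertions and deletions into an $O(\sqrt{\delta\log(1/\delta)})$ fraction of errors and erasures, which gives positive rate for small $\delta$. Elimelech, Albert, and Barg \cite{EAB26} obtain asymptotically good approximate codes from random classical deletion codes, for deletion fractions governed by the longest common subsequences of random words. A route through binary codes that correct the same fraction of worst-case deletions cannot approach $1/2$, since Guruswami, He, and Li \cite{GHL21} proved that the zero-rate threshold of such codes is strictly smaller. For the QDC$_p$, the elementary lower bound on the coherent information of the maximally mixed input is $1-2p-h(p)$ per qubit, and it is positive only up to $p\approx0.17$.

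As far as we know, it was open in both models whether qubit codes of positive rate exist for every $p<1/2$, even without any requirement of efficiency. We show that they do.

\begin{theorem}\label{thm:random}
Let $p=1/2-\eps\in(0,1/2)$. There is an explicit and efficient family of qubit codes, with isometric encoders, that (1) has rate at least $c_0\eps^2/\log(1/\eps)$ for an absolute constant $c_0>0$, and (2) has error $2^{-\Omega(N)}$ on the QDC$_p$.
\end{theorem}

\begin{theorem}\label{thm:worst}
Let $p=1/2-\eps\in(0,1/2)$. There is an explicit and efficient family of qubit codes that (1) has rate $\eps^{O(1)}$, and (2) has error $2^{-\Omega(N)}$ for every set of at most $pN$ deleted positions. The encoder and the decoder toss private coins and share no randomness.
\end{theorem}

A code for every pattern of at most $pN$ deletions, with $p>1/2$, would also work on the QDC$_{1/2}$. So the erasure bound gives the following.

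\begin{corollary}
For both independent and worst-case qubit deletions, the supremum of the deletion fractions correctable with positive rate and vanishing error is $1/2$. Moreover $c_0\eps^2/\log(1/\eps)\le Q(1/2-\eps)\le2\eps$.
\end{corollary}

Some error is unavoidable in Theorem~\ref{thm:worst}. A code that corrects $t$ deletions exactly also corrects $t$ erasures exactly, and for qubits this forces $t\le N/3+O(1)$ by a bound of Rains \cite{Rains99}. Our results locate the threshold, but they do not determine the order of the optimal rate near it.

\subsection{Other related work}

Most work on quantum deletion codes concerns exact correction of a few deletions. Nakayama and Hagiwara \cite{NH20} gave a code for one deletion. Ouyang \cite{Ouyang21} and Shibayama and Hagiwara \cite{SH21} observed that deletions and erasures are equivalent for permutation-invariant codes. Further codes of this kind, and their relation to bosonic codes, appear in \cite{AAB24,AAB25}. The symmetric subspace of $N$ qubits has dimension $N+1$, so permutation-invariant qubit codes have vanishing rate. Hagiwara \cite{Hag23} builds deletion codes from quantum Reed--Solomon codes.

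For errors other than deletions, it is known that allowing a small failure probability can increase the tolerable noise \cite{CGS05,BGG24}. For the classical deletion channel, concatenation with buffers has since been pushed all the way to capacity \cite{Rub22,PLW22}. The classical counterpart of Theorem~\ref{thm:worst}, with a randomized encoder and a fixed deletion pattern, is the oblivious model of \cite{GL20}.

\subsection{Our approach}

We start from the scheme of Guruswami and Li \cite{GL19}. They duplicate each bit so many times that the channel affects it only through the number of surviving copies, separate constant-size pieces by buffers, and leave the rare failures to an outer code based on synchronization strings \cite{HS17}.

We replace copying by spreading a single excitation. A qubit is stored in two \emph{rails} of $m$ qubits each. The basis state $\ket b$ becomes a uniform superposition over all ways to put one $1$ in rail $b$, with $0$s everywhere else. Each rail is permutation invariant, so again only the number of survivors matters. If the $1$ survives, the channel has taken only $0$s and has learned almost nothing. If the $1$ is deleted, the decoder finds both rails empty and declares an erasure. The erasure probability is about $p$ however large $m$ is, so duplication costs nothing in the threshold. A rail is also almost entirely $0$, and so the decoder can locate long runs of $1$s between rails while hardly disturbing the data. As in \cite{GL19}, these runs serve as buffers, and duplicated runs of length $1$ and $2$ carry classical symbols.

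A worst-case pattern could remove every buffer, or one rail of every pair. For Theorem~\ref{thm:worst} we therefore cut the rails into cells and interleave the cells at random. We write the label of a cell on every one of its qubits, as a rotation angle. The decoder reads the labels from a sparse random sample of the received qubits.

Several ingredients are known. The dual-rail encoding is the standard way to turn photon loss into erasure \cite{CY95}. W states were used against erasures in \cite{Faist20}, and the use of permutation invariance against deletions is from \cite{Ouyang21,SH21}. Leahy, Touchette, and Yao \cite{LTY19} already placed barriers and synchronization symbols between chunks of quantum data, but their chunks must arrive untouched. Our contribution is a way to synchronize when every piece of the codeword loses nearly half of its qubits, together with an analysis (Lemma~\ref{lem:main}) that reduces the whole decoder to three classical tail bounds.

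\section{Preliminaries}

\textbf{General notation.}
Logarithms are binary, $h$ is the binary entropy function, and $[a]=\{1,\dots,a\}$. A \emph{run} of a word is a maximal interval of equal symbols. The number $p$ is fixed. Constants in $2^{-\Omega(N)}$ and $\poly(N)$ may depend on it, and so may the finite gate set of our circuits. Constants in bounds stated in terms of $\eps$ are absolute.

\medskip\noindent\textbf{Codes.}
For $S\subseteq[N]$, the channel $\Del_S$ traces out the qubits outside $S$ and outputs the remaining $|S|$ qubits in order. A code of rate $k/N$ is a channel $\Enc$ from $k$ qubits to $N$ qubits, together with a decoder $\Dec$ for each received length. For a pure state $\psi$ of the message and a reference system, the \emph{error on $\psi$} over a channel $\mathcal N$ is
\[
1-\bra\psi\,\big((\Dec\circ\,\mathcal N\circ\Enc)\otimes\mathrm{id}\big)(\ket\psi\bra\psi)\,\ket\psi .
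\]
The \emph{error} of the code is the supremum over $\psi$, and $Q(p)$ is the supremum of the rates of families with $N\to\infty$ and vanishing error on the QDC$_p$. For fixed $\psi$, we can compute the error by conditioning on $S$ and on all classical coins and then averaging. We omit identities on the reference system.

\medskip\noindent\textbf{Concentration bounds.}
Let $X$ be a sum of $t$ independent random variables with values in $[0,1]$. The Hoeffding and Chernoff bounds state that
\begin{align}
\Pr[X\ge\E X+a],\ \Pr[X\le\E X-a]\ &\le\ \exp(-2a^2/t) &&\text{for } a\ge0,\label{eq:hoef}\\
\Pr[X\ge2\mu]\ &\le\ \exp(-\mu/3) &&\text{for } \mu\ge\E X.\label{eq:cher}
\end{align}

\noindent\textbf{Indexing.}
A \emph{matching} between words $s$ and $s'$ is a sequence of pairs $(i,i')$, strictly increasing in both coordinates, with $s_i=s'_{i'}$. A largest matching can be found in quadratic time. A word $s$ of length $K$ is \emph{$\tau$-self-matching} if every matching between $s$ and itself has at most $\tau K$ pairs with $i\ne i'$.

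\begin{theorem}[Haeupler and Shahrasbi \cite{HS17}]\label{thm:hs}
For every $\tau\in(0,1/2)$ there are an alphabet $\Sigma$ of size $\tau^{-O(1)}$ and a deterministic algorithm that, for all large $K$, outputs a $\tau$-self-matching word in $\Sigma^K$ in time $\poly(K)$.
\end{theorem}

The next lemma is a simple case of the global decoding argument of \cite{HS17}.

\begin{lemma}\label{lem:index}
Let $s\in\Sigma^K$ be $\tau$-self-matching and let $\Gamma\subseteq[K]$. Consider a list that contains one \emph{genuine} item with symbol $s_c$ for each $c\in\Gamma$, in increasing order of $c$, and at most $f$ \emph{spurious} items with arbitrary symbols and locations. Take a largest matching between $s$ and the symbols of the list. Then, with at most $2(f+\tau K)$ exceptions, each $c\in\Gamma$ is matched to its own item and each $c\notin\Gamma$ is unmatched.
\end{lemma}

\begin{proof}
Call a pair wrong unless it joins some $c\in\Gamma$ to its own item. At most $f$ wrong pairs use a spurious item. The other wrong pairs give a matching of $s$ with itself that has no pair $(i,i)$, so there are at most $\tau K$ of them. Hence at most $f+\tau K$ indices outside $\Gamma$ are matched. The matching has at least $|\Gamma|$ pairs, so at most $f+\tau K$ indices in $\Gamma$ miss their own item.
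\end{proof}

\noindent\textbf{Outer codes.}
Our outer codes must correct almost $n/2$ erasures together with a few errors.

\begin{definition}\label{def:robust}
An \emph{outer code} is an isometry $G$ from the message space to $(\mathbb C^q)^{\otimes n}$, with a decoder that receives $n$ qudits and a set $E'\subseteq[n]$ of \emph{flagged} indices. Let $\cE$ be a family of subsets of $[n]$ that is closed under taking subsets. The code is \emph{$(\cE,\kappa)$-robust} if the following holds whenever $E_0\in\cE$, $|F|\le\kappa n$ and $E'\subseteq E_0\cup F$. For every operator $M$ supported on $E'\cup F$, and every Kraus operator $\Lambda$ of the decoder with flags $E'$, the operator $\Lambda MG$ is a multiple of the identity.
\end{definition}

The following two lemmas use standard methods and are proved in Appendix~\ref{app:outer}. In both, $0<\eps\le1/10$, and the codes are explicit and efficient and exist for infinitely many $n$.

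\begin{lemma}\label{lem:qudit}
For some $q=O(\eps^{-2})$ that is a power of $2$, there are $(\cE,\eps/12)$-robust stabilizer codes that encode $\Omega(\eps n)$ qudits, where $\cE$ consists of all sets of size at most $(1/2-\eps/2)n$.
\end{lemma}

\begin{lemma}\label{lem:qubit}
For $q=2$ there are $(\cE,\kappa)$-robust codes of rate $\Omega(\eps)$, where $\kappa=\Theta(\eps/\log(1/\eps))$, $\kappa\le\eps$, and $\cE$ has the following property. A random set that contains each index independently with probability at most $1/2-\eps/2$ lies in $\cE$ with probability $1-2^{-\Omega(n)}$.
\end{lemma}

\section{Efficient codes for qubit deletions with $p$ approaching $1/2$}

We assume throughout that $\eps\le1/10$. For Theorem~\ref{thm:worst} this loses nothing. For Theorem~\ref{thm:random} with $p<2/5$, the decoder can delete further qubits at random to simulate the QDC$_{2/5}$.

\subsection{Duplicating a qudit}\label{sec:dup}

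Both constructions fit the following template. Fix an $(\cE,\kappa)$-robust outer code $G$.

\medskip\noindent\textbf{Encoding.}
A \emph{layout} consists of pairwise disjoint \emph{rails} $R_{j,b}\subseteq[N]$ of a common size $m$, for $j\in[n]$ and $b\in\{0,\dots,q-1\}$, and single-qubit unitaries $T_1,\dots,T_N$, called the \emph{dressing}. The \emph{W state} on a nonempty set of qubits is the uniform superposition of the strings of weight one on that set. The \emph{duplication isometry} $V$ acts on $\ket{b_1\cdots b_n}$ as follows. It prepares the W state on $R_{j,b_j}$ for every $j$, prepares $\ket0$ in all other positions, and then applies $T_1\otimes\dots\otimes T_N$. The encoder is $VG$.

\medskip\noindent\textbf{Decoding.}
\begin{itemize}
\item \emph{Parsing.} Perform a projective measurement that is diagonal in the computational basis. From its outcome, compute pairwise disjoint sets $\hat C_{j,b}$ of received positions and a guess for the dressing on each of these positions. This step is specific to each construction.
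\item \emph{Deduplication.} For each $j$, flag $j$ if some $\hat C_{j,b}$ is empty or has more than $m$ elements. Otherwise undo the guessed dressing on $\bigcup_b\hat C_{j,b}$. On these qubits let $\ket{\omega_b}$ be the W state on $\hat C_{j,b}$, padded with $0$s. Measure the projector onto the span of the $q$ orthonormal states $\ket{\omega_b}$. On success apply $\ket{\omega_b}\mapsto\ket b$, and on failure flag $j$. Set every flagged qudit to $\ket0$ and discard all other qubits.
\item \emph{Outer decoding.} Run the outer decoder on the $n$ qudits and the flags.
\end{itemize}

\noindent\textbf{Notation.}
Fix the layout, the set $S$ of kept positions, and the coins of the decoder. We identify each received position with the element of $S$ it came from. A \emph{system of cores} is a choice of sets $C_{j,b}\subseteq R_{j,b}\cap S$, with $C_{j,b}\ne R_{j,b}$, such that for each $j$ one of two things holds: all $q$ sets $C_{j,b}$ have the same size (possibly zero), or $q=2$ and both are nonempty. The cores are the sets we hope Parsing will return. The \emph{rest} consists of all positions of $[N]$ outside the cores, including the deleted ones. Define $\theta_{j,b}\in[0,\pi/2)$ and $\phi_j$ by
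\[
\sin^2\theta_{j,b}=|C_{j,b}|/m,\qquad \phi_j=(\theta_{j,0}-\theta_{j,1})/2 .
\]

A state $\chi$ of the cores is \emph{sparse} if, with the dressing undone, it is supported on strings with at most one $1$ in each core. A binary string $x$ on the rest is \emph{good} if two conditions hold. First, Parsing produces one and the same outcome, with certainty, on all states $\ket x\otimes\ket\chi$ with $\chi$ sparse. Second, this outcome \emph{misparses} at most $\kappa n/3$ indices. Here $j$ is misparsed if $\hat C_{j,b}\neq C_{j,b}$ for some $b$, or if the guessed dressing is wrong somewhere on these sets. Finally, a set $E\subseteq[n]$ is \emph{light} if $E\subseteq E_0\cup J$ for some $E_0\in\cE$ and some $J$ with $|J|\le\kappa n/3$.

\begin{lemma}\label{lem:main}
Fix a system of cores and an input state $\psi$, and define three probabilities.
\begin{enumerate}
\item Measure $G\psi$ in the computational basis to get $b_1,\dots,b_n$, and pick $i_j\in R_{j,b_j}$ uniformly and independently. Let $\xi_1$ be the probability that $\{j:i_j\notin C_{j,b_j}\}$ is not light.
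\item Measure the rest of $VG\psi$ in the computational basis. Let $\xi_2$ be the probability that the result is not good.
\item Let $\xi_3$ be the probability that a sum of independent Bernoulli variables with means $\sin^2\phi_1,\dots,\sin^2\phi_n$ exceeds $\kappa n/3$.
\end{enumerate}
Then the error on $\psi$ over $\Del_S$ is at most $3(\xi_1+\xi_2+\xi_3)$.
\end{lemma}

The measurements in the statement only define the numbers $\xi_i$. Nobody performs them.

\begin{proof}
We approximate $VG\psi$ by a sum of terms on each of which decoding is exact, and then use the linearity of quantum error correction \cite{KL97}.

\emph{Balancing the rails.}
Before the dressing, $V$ is a tensor product of maps $V_j$ into the rails of $j$, with $\ket0$ on all other positions. We have
\[
V_j\ket b=\sin\theta_{j,b}\ket{\mathrm{in}_b}+\cos\theta_{j,b}\ket{\mathrm{out}_b},
\]
where $\ket{\mathrm{in}_b}$ and $\ket{\mathrm{out}_b}$ are the W states on $C_{j,b}$ and on $R_{j,b}\setminus C_{j,b}$, padded with $0$s. The first term is absent if the core is empty. If $\phi_j=0$, then all cores of $j$ have the same size, and we put $U_j=V_j$. Otherwise $q=2$. In that case we put $\theta=(\theta_{j,0}+\theta_{j,1})/2$ and
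\[
U_j\ket b=\sin\theta\ket{\mathrm{in}_b}+\cos\theta\ket{\mathrm{out}_b},\qquad
U'_j\ket b=(-1)^b\big(\cos\theta\ket{\mathrm{in}_b}-\sin\theta\ket{\mathrm{out}_b}\big).
\]
These are isometries with orthogonal ranges. Since $\theta_{j,b}=\theta+(-1)^b\phi_j$, we have $V_j=\cos\phi_j\,U_j+\sin\phi_j\,U'_j$.

Expanding the product gives $V=\sum_F\alpha_FU_F$, where $F$ ranges over subsets of $\{j:\phi_j\ne0\}$. Here $U_F$ applies $U'_j$ for $j\in F$ and $U_j$ for $j\notin F$, followed by the dressing, and $\alpha_F=\prod_{j\in F}\sin\phi_j\prod_{j\notin F}\cos\phi_j$. The $U_F$ are isometries with pairwise orthogonal ranges. So if $V'$ is the part of the sum with $|F|\le\kappa n/3$, then $\|(V-V')G\psi\|^2=\xi_3$.

\emph{Removing unlikely events.}
For $E\subseteq[n]$, let $\Pi_E$ project onto the states in which, with the dressing undone, the cores of $j$ are all $0$ precisely for $j\in E$. Put $Q_1=\sum_{E\text{ light}}\Pi_E$ and $Q_2=\sum_{x\text{ good}}\ket x\bra x$. Measuring all of $VG\psi$ with the dressing undone finds $1$s at positions $i_1,\dots,i_n$ distributed as in the statement. Thus $\|(I-Q_1)VG\psi\|^2=\xi_1$. By definition, $\|(I-Q_2)VG\psi\|^2=\xi_2$. From the identity
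\[
V-Q_2Q_1V'=(I-Q_2)V+Q_2(I-Q_1)V+Q_2Q_1(V-V')
\]
we get
\begin{equation}\label{eq:approx}
\|VG\psi-Q_2Q_1V'G\psi\|^2\le3(\xi_1+\xi_2+\xi_3).
\end{equation}

\emph{Each remaining term is decoded exactly.}
The map $Q_2Q_1V'$ is a linear combination of maps $H=\ket x\bra x\,\Pi_EU_F$ with $x$ good, $E$ light and $|F|\le\kappa n/3$. Fix one of them. For $j\notin E$, the projector $\Pi_E$ keeps the component $\ket{\mathrm{in}_b}$. Its coefficient does not depend on $b$, except for the sign $(-1)^b$ when $j\in F$, and its state on the rest does not depend on $b$. For $j\in E$, the projector keeps $\ket{\mathrm{out}_b}$. This vector is $0$ on the cores, and $\bra x$ turns its remaining part into a scalar depending on $b$. Let $\Omega_j$ map $\ket b$ to the W state on $C_{j,b}$, padded with $0$s on the other cores of $j$, and let $T_{\rm core}$ be the dressing of the cores. Then
\[
H=\ket x\otimes T_{\rm core}\Big(\bigotimes_{j\notin E}\Omega_j\otimes\bigotimes_{j\in E}\ket{0\cdots0}\bra0\Big)M
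\]
for an operator $M$ on the outer qudits that is supported on $E\cup F$.

The channel traces out only positions of the rest, which is in a basis state. Since $x$ is good, Parsing has a certain outcome and does not change the state. Let $Z$ be the set of misparsed indices. For $j\notin Z$, Deduplication inverts $\Omega_j$ if $j\notin E$, and it flags $j$ and outputs $\ket0$ if $j\in E$. The sets $\hat C_{j,b}$ are disjoint, so all its other operations touch only the rest and the cores of indices in $Z$. Hence composing $H$ with any Kraus operator of these steps yields an operator on the $n$ qudits supported on $E\cup F\cup Z$. When this operator is nonzero, the flags $E'$ satisfy $E\setminus Z\subseteq E'\subseteq E\cup Z$.

Write $E\subseteq E_0\cup J$ as in the definition of a light set, and let $F^*=F\cup J\cup Z$. Then $|F^*|\le\kappa n$, $E'\subseteq E_0\cup F^*$, and $E\cup F\cup Z\subseteq E'\cup F^*$. By Definition~\ref{def:robust}, every Kraus operator of $\Dec\circ\Del_S$, composed with $HG$, is a multiple of the identity.

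By linearity the same holds with $Q_2Q_1V'$ in place of $H$. So an isometric dilation $L$ of $\Dec\circ\Del_S$ satisfies $LQ_2Q_1V'G\psi=\psi\otimes v$ for some vector $v$ of the environment. The error on $\psi$ is the squared norm of $((I-\ket\psi\bra\psi)\otimes I)\,LVG\psi$. This projector annihilates $\psi\otimes v$, so the error is at most the left side of \eqref{eq:approx}.
\end{proof}

\subsection{Construction for random deletions}\label{sec:random}

In this section we prove Theorem~\ref{thm:random}.

\medskip\noindent\textbf{The code.}
Take the outer code of Lemma~\ref{lem:qubit}, so that $q=2$. Let $\eta=1-p$, $K=2n$ and $\tau=\kappa/100$. Theorem~\ref{thm:hs} gives a $\tau$-self-matching word $s$ of length $K$ whose symbols we write as $s_c=(s_{c,1},\dots,s_{c,r})\in\{0,1\}^r$, with $r=O(\log(1/\eps))$. For a sufficiently large absolute constant $\alpha\ge100$, set
\[
B=\ceil{\alpha\log(1/\eps)},\qquad m=\ceil{\alpha/\kappa},\qquad \delta=\frac{\kappa}{200(r+2)} .
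\]
The codeword consists of $K$ consecutive \emph{cells}. Cell $c=2j-1+b$ has the form
\[
\underbrace{1^{3B}}_{\text{buffer}}\ \ 
\underbrace{0^B\,1^{(1+s_{c,1})B}\cdots0^B\,1^{(1+s_{c,r})B}}_{\text{header}}\ \ 
\underbrace{R_{j,b}}_{m\text{ qubits}}\ \ 
\underbrace{1^{3B}}_{\text{buffer}} .
\]
In the language of \S\ref{sec:dup}, the dressing is a bit flip at each displayed $1$ and the identity elsewhere.

\medskip\noindent\textbf{Rate.}
A cell has length at most $m+(3r+6)B=O(\log(1/\eps)/\eps)$. The outer code has rate $\Omega(\eps)$, so the total rate is $\Omega(\eps^2/\log(1/\eps))$.

\medskip\noindent\textbf{Decoding algorithm.}
We only need to specify Parsing. To a classical received word we associate a list of items as follows.
\begin{itemize}
\item \emph{Buffers.} Runs of $1$s longer than $5\eta B/2$ are \emph{decoding buffers}. The subwords between consecutive decoding buffers are \emph{windows}. Each window starts with a $0$.
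\item \emph{Items.} Each window with more than $2r$ runs gives an item. Bit $t$ of the item's \emph{symbol} is $1$ if run number $2t$ of the window is longer than $3\eta B/2$, and is $0$ otherwise. The item's \emph{segment} consists of the positions of the window after run number $2r$, except for the first two and the last two of them.
\end{itemize}
The decoder computes this list reversibly, erases its workspace by uncomputing, and measures only the list. It then finds a largest matching between $s$ and the symbols. The set $\hat C_{j,b}$ is the segment matched to cell $2j-1+b$, or is empty if there is none. The guessed dressing is the identity.

\medskip\noindent\textbf{Runtime.}
The word $s$ and the outer code are constructed in polynomial time. Duplication and Deduplication apply $n$ operations on $O(m)$ qubits each. The list of items and the matching are classical polynomial time computations. So the code is explicit and efficient.

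\medskip\noindent\textbf{Correctness.}
Call a cell \emph{clean} if its rail keeps between $m/3$ and $2m/3$ positions, and each of its $2r+2$ displayed runs, of length $tB$ say, keeps a number of positions within $B/8$ of $t\eta B$. These events are independent across cells. As $1/2\le\eta\le3/5$, the bound \eqref{eq:hoef} shows that a cell is unclean with probability at most
\[
2(2r+2)\exp(-B/96)+2\exp(-2m/225)\le\delta
\]
when $\alpha$ is large. By \eqref{eq:cher}, with probability $1-2^{-\Omega(n)}$,
\begin{equation}\label{eq:clean}
\text{at most } 4\delta n\le\kappa n/100 \text{ cells are unclean.}
\end{equation}

Let $J$ be the set of indices $j$ that have an unclean cell. For $j\in J$ we take both cores empty. For $j\notin J$, let $C_{j,b}$ consist of the kept positions of $R_{j,b}$ other than the first two and the last two. Then $|C_{j,b}|/m\in[1/4,3/4]$, and we have a system of cores. Fix $\psi$. We show that each $\xi_i$ in Lemma~\ref{lem:main} has expectation $2^{-\Omega(n)}$ over $S$.

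\emph{Erasures ($\xi_1$).}
Condition on $b_1,\dots,b_n$, whose distribution does not depend on $S$. Let $E_0$ be the set of $j$ for which $i_j$ is deleted, or is one of the first two or last two kept positions of its rail. Over the choice of $S$ and the $i_j$, the events $j\in E_0$ are independent. Each has probability at most $p+4/m\le1/2-\eps/2$, so $E_0\in\cE$ with probability $1-2^{-\Omega(n)}$. The set $\{j:i_j\notin C_{j,b_j}\}$ is contained in $E_0\cup J$, so it is light whenever $E_0\in\cE$ and \eqref{eq:clean} holds.

\emph{Parsing ($\xi_2$).}
A measured string $x$ agrees with the displayed buffers and headers, and has at most one $1$ in each rail. Fill each core with any string of weight at most one, and consider the resulting received word. In a clean cell, the length of every displayed run of $1$s is on the correct side of both thresholds, with a margin of at least $\eta B/2-B/8>1$. The rail contains at most two $1$s, which cannot form a decoding buffer by themselves. A $1$ in the first or last kept position of the rail lengthens the neighboring run by exactly one. A $1$ in the core joins neither the header nor the buffer, because one of the two rail positions on each side of the core holds a $0$.

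Therefore each clean cell $c$ yields exactly one window, and this window gives an item with symbol $s_c$. Call these items genuine. Neither they nor the decoding buffers depend on the filling, and the other windows contain no core position. So the entire list is independent of the filling, which is the first condition for $x$ to be good.

Call $j$ \emph{marginal} if $x$ has a $1$ in the first or last kept position of one of its rails. If $j\notin J$ is not marginal, then the segments of its two genuine items are exactly its cores. Given $S$ and $b_1,\dots,b_n$, the indices are marginal independently, each with probability at most $2/m\le\kappa/50$. By \eqref{eq:cher}, at most $\kappa n/25$ are marginal, except with probability $2^{-\Omega(n)}$.

Every $0$ of a clean cell lies in that cell's own window. So the window of a spurious item starts with a run of $0$s that begins in an unclean cell. Such a cell has no core and contains at most $r+2$ runs of $0$s. Under \eqref{eq:clean} there are thus at most $4\delta n(r+2)=\kappa n/50$ spurious items. Since $\tau K=\kappa n/50$, Lemma~\ref{lem:index} has at most $2\kappa n/25$ exceptions. A misparsed index lies in $J$, is marginal, or has an exceptional cell. The number of these is at most $(1/100+1/25+2/25)\kappa n<\kappa n/3$, so $x$ is good.

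\emph{Imbalance ($\xi_3$).}
Let $k_{j,b}=|R_{j,b}\cap S|$. The function $\arcsin\sqrt\rho$ has derivative at most $2$ on $[1/4,3/4]$, and $\phi_j=0$ for $j\in J$. So for all $j$,
\[
\sin^2\phi_j\le(k_{j,0}-k_{j,1})^2/m^2 .
\]
The right sides lie in $[0,1]$, are independent over $j$, and have mean $2p\eta/m\le\kappa/6$. After averaging over $S$, the sum that defines $\xi_3$ is therefore stochastically dominated by a $\mathrm{Binomial}(n,\kappa/6)$ variable. By \eqref{eq:cher}, $\E\xi_3\le\exp(-\kappa n/18)$.

Lemma~\ref{lem:main} now bounds the error by $2^{-\Omega(n)}=2^{-\Omega(N)}$, uniformly in $\psi$. Theorem~\ref{thm:random} follows.\qed

\subsection{Construction for worst-case deletions}\label{sec:worst}

In this section we prove Theorem~\ref{thm:worst}.

\medskip\noindent\textbf{The code.}
Take the outer code of Lemma~\ref{lem:qudit}, so that $\kappa=\eps/12$. Set
\[
d=\ceil{50\eps^{-2}\ln(20q/\eps)},\qquad K=qdn,\qquad\tau=\frac{\kappa}{102\,qd}.
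\]
Let $s\in\Sigma^K$ be $\tau$-self-matching. A \emph{label} is a pair in $\Sigma\times\{0,\dots,q-1\}$. We number the labels by $u\in[A]$, where $A=q|\Sigma|$. Let $T^{(u)}$ be the real rotation with
\[
T^{(u)}\ket0=\sqrt{1-u/A}\,\ket0+\sqrt{u/A}\,\ket1 .
\]
Let $w\ge4A$ be the least integer for which
\begin{equation}\label{eq:zeta}
\zeta:=2(w+1)\exp\Big(-\frac{w}{8A^2}\Big)\le\frac{\tau}{2e\ceil{100/\eps}},
\end{equation}
and put $g=w\ceil{2/\tau}$ and $\ell=g\ceil{100/\eps}$. The encoder picks a random layout as follows.
\begin{itemize}
\item \emph{Cells.} Divide the $N=K\ell$ positions into $n$ consecutive \emph{blocks}, each block into $d$ \emph{rows}, and each row into $q$ \emph{cells} of length $\ell$. Number the cells $1,\dots,K$ from left to right.
\item \emph{Rails.} Independently for each row, assign the values $0,\dots,q-1$ to its cells by a uniformly random cyclic shift. Let $a_c$ be the value of cell $c$. The rail $R_{j,b}$ is the union of the $d$ cells of block $j$ with value $b$, so $m=d\ell$.
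\item \emph{Dressing.} Apply $T^{(u)}$ to every qubit of cell $c$, where $u$ is the label $(s_c,a_c)$.
\end{itemize}

\noindent\textbf{Rate.}
Each of $q,d,1/\tau,A,w,g,\ell$ is $\eps^{-O(1)}$. So the rate is $\Omega(\eps/(qd\ell))=\eps^{O(1)}$.

\medskip\noindent\textbf{Decoding algorithm.}
Parsing has three steps.
\begin{itemize}
\item \emph{Probes.} Cut the received sequence into \emph{intervals} of length $g$, ignoring an incomplete last one. Cut each interval into \emph{slots} of length $w$. Independently in each interval, choose a uniformly random slot as a \emph{probe} and measure it in the computational basis. If the result has weight $y$, the probe \emph{reads} the label $u\in[A]$ nearest to $Ay/w$.
\item \emph{Items.} Each maximal group of consecutive probes that read the same label $(\sigma,b)$ gives an item with symbol $\sigma$ and value $b$. Its segment consists of the unmeasured positions between the first and last probe of the group. The guessed dressing on the segment is the rotation belonging to that label.
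\item \emph{Trimming.} Find a largest matching between $s$ and the symbols. Let $\hat D_{j,b}$ be the union of the segments of the items that have value $b$ and are matched to cells of block $j$. Let $\hat C_{j,b}$ consist of the first $\min_{b'}|\hat D_{j,b'}|$ positions of $\hat D_{j,b}$.
\end{itemize}

\noindent\textbf{Runtime.}
Parsing consists of single-qubit measurements and a classical polynomial time computation. The other steps are as in \S\ref{sec:random}, with operations on $O(qm)$ qubits.

\medskip\noindent\textbf{Correctness.}
Fix $\psi$ and a set $S$ with $|S|\ge(1/2+\eps)N$. The kept positions of cell $c$ are consecutive in the received sequence. Let $k_c$ be their number. A probe \emph{belongs} to $c$ if all its positions come from $c$. A cell is \emph{visible} if some probe belongs to it. Let $D_c$ be the set of unmeasured positions between the first and last probe that belong to $c$; it is empty if there are fewer than two such probes. Let $D_{j,b}$ be the union of the sets $D_c$ over the cells of $R_{j,b}$, and let $C_{j,b}$ consist of the first $\min_{b'}|D_{j,b'}|$ positions of $D_{j,b}$. The cores of each $j$ have equal sizes, and no $D_c$ is a whole cell. So this is a system of cores, and $\xi_3=0$. It remains to bound the expectations of $\xi_1$ and $\xi_2$ over the shifts and the choice of probes.

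\emph{Erasures ($\xi_1$).}
The kept part of cell $c$ contains at least $k_c/g-2$ whole intervals. Each of them, except the first and the last, contributes $g-w$ positions to $D_c$. Hence for every choice of probes,
\begin{equation}\label{eq:Dc}
|D_c|\ge(k_c/g-4)(g-w)\ge k_c-4g-\ell w/g\ge k_c-\eps\ell/10 .
\end{equation}
Let $\eta_j$ and $\eta_{j,b}$ be the fractions of positions kept in block $j$ and in $R_{j,b}$. By \eqref{eq:Dc},
\[
|C_{j,b}|/m\ \ge\ \rho_j:=\max\big(0,\ \min\nolimits_{b'}\eta_{j,b'}-\eps/10\big).
\]
Over the shifts, $\eta_{j,b}$ is an average of $d$ independent variables in $[0,1]$ and has mean $\eta_j$. By \eqref{eq:hoef}, the probability that $\eta_{j,b}<\eta_j-\eps/10$ for some $b$ is at most $q\exp(-d\eps^2/50)\le\eps/20$. Thus $\E\rho_j\ge\eta_j-\eps/4$.

Given the shifts, the probes and $b_1,\dots,b_n$, the events $i_j\notin C_{j,b_j}$ are independent and have probabilities at most $1-\rho_j$. Each $\rho_j$ depends only on the shifts in block $j$. So the number of these events is stochastically dominated by a sum of independent Bernoulli variables with total mean
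\[
\sum_j(1-\E\rho_j)\le\sum_j(1-\eta_j+\eps/4)\le(1/2-3\eps/4)n .
\]
Every set of size at most $(1/2-\eps/2)n$ is light, so \eqref{eq:hoef} gives $\E\xi_1\le\exp(-\eps^2n/8)$.

\emph{Faulty probes.}
A probe is \emph{faulty} if it belongs to no cell, or if it belongs to a cell and reads a label other than that cell's. At most $K$ slots contain positions from two different cells, and each is chosen with probability $w/g\le\tau/2$. The intervals choose independently. By \eqref{eq:cher}, at most $\tau K$ probes belong to no cell, except with probability $\exp(-\tau K/6)$.

Now fix the shifts and the probes, and consider a probe that belongs to a cell with label $u$. Before the dressing, the cell contains at most one $1$. So the state of the probe is supported on the span $\mathcal H$ of the $w+1$ orthonormal vectors $(T^{(u)})^{\otimes w}\ket z$, where $z$ has weight at most one. Measuring one of these product vectors gives $w$ independent bits whose expected sum is within $1$ of $uw/A$. A wrong reading requires a deviation of at least $w/(2A)-1\ge w/(4A)$ from this expectation, which has probability at most $2\exp(-w/(8A^2))$. Therefore the projector onto wrong readings, compressed to $\mathcal H$, has trace at most $\zeta$, and hence norm at most $\zeta$.

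The joint state of any $t$ such probes is supported on the tensor product of their spaces $\mathcal H$. So all $t$ read wrongly with probability at most $\zeta^t$, however entangled they are. There are at most $N/g=K\ceil{100/\eps}$ probes. Taking $t=\ceil{\tau K}$, a union bound and \eqref{eq:zeta} show that at least $t$ of them read wrongly with probability at most $(eK\ceil{100/\eps}\zeta/t)^t\le2^{-t}$. In total, with probability $1-2^{-\Omega(n)}$ at most $2\tau K$ probes are faulty.

\emph{Parsing ($\xi_2$).}
The probes lie in the rest, so a string $x$ on the rest determines the outcome of Parsing. We claim that $x$ is good whenever at most $2\tau K$ probes are faulty.

Call a visible cell \emph{genuine} if the probes that belong to it read its label and form exactly one group. The item of this group has symbol $s_c$, value $a_c$ and segment $D_c$. All other items are spurious. A \emph{collision} is a pair of consecutive probes, neither of them faulty, that belong to different cells $c<c'$ and read the same label. The pairs $(c,c')$ of all collisions form a matching of $s$ with itself, so there are at most $\tau K$ collisions.

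If a visible cell is not genuine, then one of its probes is faulty, is next to a faulty probe, or takes part in a collision. A faulty probe accounts for at most three cells and a collision for two. So at most $8\tau K$ visible cells are not genuine.

Next consider the first probe of a spurious item. If it is not faulty and does not directly follow a faulty probe, then it is the first probe of its cell, and that cell is not genuine. So there are at most $2\tau K+2\tau K+8\tau K=12\tau K$ spurious items. Lemma~\ref{lem:index} then has at most $26\tau K$ exceptions.

Thus all but $8\tau K+26\tau K=\kappa n/3$ cells are either genuine and matched to their own item, or invisible and unmatched. If every cell of block $j$ is of one of these two kinds, then $\hat D_{j,b}=D_{j,b}$ for all $b$, and the guessed dressing on these sets is correct. Such a $j$ is not misparsed. This proves the claim, and so $\E\xi_2=2^{-\Omega(n)}$.

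By Lemma~\ref{lem:main} the error is $2^{-\Omega(N)}$, uniformly in $\psi$ and $S$. Theorem~\ref{thm:worst} follows.\qed

\subsection{Remarks on alternative constructions}

The most direct quantum version of \cite{GL19} would map $\ket b$ to $\ket b^{\otimes m}$. Then a single deleted copy reveals $b$ to the environment and dephases the qubit. Another natural attempt is to place a constant-size erasure code between buffers. Its decoder needs to know which of its own qubits are missing, and the buffers do not supply this. The rails avoid both problems. The environment learns $b$ outright only by taking the one excited qubit, and the positions lost inside a rail are irrelevant.

The random shifts in \S\ref{sec:worst} cannot simply be fixed. With known rails, a pattern could keep one rail of a block and delete the others. In an $\eps$ fraction of the blocks this is affordable for the outer code, but Trimming also makes a whole block useless once a single rail is gone, and that costs the channel only a $1/q$ fraction of the block. The shifts make all rails of a typical block lose about the same number of qubits.

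\section{Future work and open questions}

The worst-case model of this paper lets the channel choose any set of positions, but the choice may not depend on measurements of the codeword. A channel that measures each deleted qubit before choosing the next could stop deleting from a block as soon as it finds the excitation. Theorem~\ref{thm:worst} does not cover such channels, nor channels whose Kraus operators are linear combinations of different deletion patterns, as in the error-set model of \cite{EAB26}. We close with three questions.
\begin{enumerate}
\item What is the order of $Q(1/2-\eps)$? Our codes lose an $\Omega(1/m)$ fraction of each rail at its ends, so they need $m=\Omega(1/\eps)$. Is there an upper bound of $o(\eps)$?
\item Is the threshold still $1/2$ when the deleted positions are chosen adaptively?
\item What fraction of deletions can qubit codes of positive rate correct exactly? It is at most $1/3$.
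\end{enumerate}

\begin{thebibliography}{99}\small

\bibitem{AAB25} A.~Aydin, V.~V.~Albert, and A.~Barg. Quantum error correction beyond $SU(2)$: spin, bosonic, and permutation-invariant codes from convex geometry. arXiv:2509.20545, 2025.

\bibitem{AAB24} A.~Aydin, M.~A.~Alekseyev, and A.~Barg. A family of permutationally invariant quantum codes. arXiv:2310.05358, 2023.

\bibitem{BDS97} C.~H.~Bennett, D.~P.~DiVincenzo, and J.~A.~Smolin. Capacities of quantum erasure channels. \emph{Phys. Rev. Lett.} 78, 1997.

\bibitem{BGG24} T.~Bergamaschi, L.~Golowich, and S.~Gunn. Approaching the quantum Singleton bound with approximate error correction. In \emph{STOC}, 2024.

\bibitem{CY95} I.~L.~Chuang and Y.~Yamamoto. Simple quantum computer. \emph{Phys. Rev. A} 52, 1995.

\bibitem{CGS05} C.~Cr\'epeau, D.~Gottesman, and A.~Smith. Approximate quantum error-correcting codes and secret sharing schemes. In \emph{EUROCRYPT}, 2005.

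\bibitem{EAB26} D.~Elimelech, V.~V.~Albert, and A.~Barg. Theory of approximate quantum error correction and the error-set model. arXiv:2607.22995, 2026.

\bibitem{Faist20} P.~Faist, S.~Nezami, V.~V.~Albert, G.~Salton, F.~Pastawski, P.~Hayden, and J.~Preskill. Continuous symmetries and approximate quantum error correction. \emph{Phys. Rev. X} 10, 2020.

\bibitem{GS96} A.~Garcia and H.~Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory} 61, 1996.

\bibitem{GHL21} V.~Guruswami, X.~He, and R.~Li. The zero-rate threshold for adversarial bit-deletions is less than $1/2$. In \emph{FOCS}, 2021.

\bibitem{GL19} V.~Guruswami and R.~Li. Polynomial time decodable codes for the binary deletion channel. \emph{IEEE Trans. Inf. Theory} 65, 2019.

\bibitem{GL20} V.~Guruswami and R.~Li. Coding against deletions in oblivious and online models. arXiv:1612.06335, 2016.

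\bibitem{HS17} B.~Haeupler and A.~Shahrasbi. Synchronization strings: codes for insertions and deletions approaching the Singleton bound. In \emph{STOC}, 2017. arXiv:1704.00807.

\bibitem{Hag23} M.~Hagiwara. Quantum deletion codes derived from quantum Reed--Solomon codes. arXiv:2306.13399, 2023.

\bibitem{KKKS06} A.~Ketkar, A.~Klappenecker, S.~Kumar, and P.~K.~Sarvepalli. Nonbinary stabilizer codes over finite fields. \emph{IEEE Trans. Inf. Theory} 52, 2006.

\bibitem{KL97} E.~Knill and R.~Laflamme. Theory of quantum error-correcting codes. \emph{Phys. Rev. A} 55, 1997.

\bibitem{LTY19} J.~Leahy, D.~Touchette, and P.~Yao. Quantum insertion-deletion channels. arXiv:1901.00984, 2019.

\bibitem{MD06} M.~Mitzenmacher and E.~Drinea. A simple lower bound for the capacity of the deletion channel. \emph{IEEE Trans. Inf. Theory} 52, 2006.

\bibitem{NH20} A.~Nakayama and M.~Hagiwara. The first quantum error-correcting code for single deletion errors. \emph{IEICE Commun. Express} 9, 2020.

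\bibitem{Ouyang21} Y.~Ouyang. Permutation-invariant quantum coding for quantum deletion channels. In \emph{ISIT}, 2021. arXiv:2102.02494.

\bibitem{PLW22} F.~Pernice, R.~Li, and M.~Wootters. Efficient capacity-achieving codes for general repeat channels. In \emph{ISIT}, 2022.

\bibitem{Rains99} E.~M.~Rains. Quantum shadow enumerators. \emph{IEEE Trans. Inf. Theory} 45, 1999.

\bibitem{Rub22} I.~Rubinstein. Explicit and efficient construction of nearly optimal rate codes for the binary deletion channel and the Poisson repeat channel. In \emph{ICALP}, 2022.

\bibitem{SL26} G.~Scala and C.~Lupo. Recovery-free CHSH nonlocality with particle loss. arXiv:2608.26407, 2026.

\bibitem{SH21} T.~Shibayama and M.~Hagiwara. Permutation-invariant quantum codes for deletion errors. arXiv:2102.03015, 2021.

\bibitem{SAKSD01} K.~W.~Shum, I.~Aleshnikov, P.~V.~Kumar, H.~Stichtenoth, and V.~Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. \emph{IEEE Trans. Inf. Theory} 47, 2001.

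\bibitem{SV90} A.~N.~Skorobogatov and S.~G.~Vl\u{a}du\c{t}. On the decoding of algebraic-geometric codes. \emph{IEEE Trans. Inf. Theory} 36, 1990.

\end{thebibliography}

\appendix

\section{Proofs of Lemmas~\ref{lem:qudit} and~\ref{lem:qubit}}\label{app:outer}

Pauli operators span the operators supported on a given set, so it is enough to check Definition~\ref{def:robust} when $M$ is a Pauli operator. For a stabilizer code, circuits for encoding and syndrome measurement are computed in polynomial time from the generators.

\begin{proof}[Proof of Lemma~\ref{lem:qudit}]
Let $q$ be the least power of $4$ with $\sqrt q-1\ge100/\eps$. We use the following facts about one-point algebraic geometry codes on the Garcia--Stichtenoth tower \cite{GS96}. For infinitely many $n$ there are a genus $\gamma\le n/(\sqrt q-1)$ and nested linear codes $\mathcal C(a)\subseteq\mathbb F_q^n$, for $2\gamma-2<a<n$, with three properties.
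\begin{itemize}
\item $\mathcal C(a)$ has dimension $a+1-\gamma$ and is constructible in time $\poly(n)$ \cite{SAKSD01}.
\item $\mathcal C(a)$ and $\mathcal C(a)^\perp$ have designed distances $n-a$ and $a-2\gamma+2$.
\item Each of these codes is decodable in polynomial time from $f$ erasures and $t$ errors when $f+2t$ is less than its designed distance minus $\gamma$ \cite{SV90}.
\end{itemize}
Let $a_1=\lfloor(1/2+\eps/8)n\rfloor$ and $a_2=\ceil{(1/2-\eps/8)n}$. The CSS code of $\mathcal C(a_2)\subseteq\mathcal C(a_1)$ (see \cite{KKKS06}) encodes $a_1-a_2\ge\eps n/4-2$ qudits. On an error $X^yZ^z$, its syndrome gives the cosets $y+\mathcal C(a_1)$ and $z+\mathcal C(a_2)^\perp$. Since $\gamma\le\eps n/100$, for both classical codes the designed distance minus $\gamma$ exceeds $(1/2-\eps/4)n$. In Definition~\ref{def:robust}, $y$ and $z$ are supported on $E'\cup F$, and
\[
|E'|+2|F|\le(1/2-\eps/2)n+3\cdot\eps n/12=(1/2-\eps/4)n .
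\]
So decoding any representatives of the two cosets, with $E'$ erased, recovers $y$ and $z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:qubit}]
Apply Lemma~\ref{lem:qudit} with its parameter equal to $1/10$, and write each qudit as $\log q$ qubits. This gives explicit and efficient qubit codes $\mathcal Q$ of length $n^*$ that correct errors on any $\beta n^*$ qubits, where the rate and $\beta\in(0,1)$ are positive absolute constants.

Choose $\lambda=\Theta(\eps/\log(1/\eps))$ with $h(2\lambda)+4\lambda\le\eps/8$. Let $a$ be a large constant depending on $\eps$, and let $k=\lfloor\eps a/8\rfloor$. Given an $[[a,k]]$ stabilizer code, call $Y\subseteq[a]$ \emph{safe} if every nonidentity Pauli operator that commutes with the stabilizer acts on more than $2\lambda a$ positions outside $Y$. (We ignore phases.) Subsets of safe sets are safe. A fixed nonidentity Pauli operator commutes with a uniformly random stabilizer with probability $(2^{a+k}-1)/(4^a-1)\le2^{k-a}$. So a fixed $Y$ with $|Y|\le(1/2-\eps/4)a$ is unsafe with probability at most
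\[
2^{h(2\lambda)a}\,4^{|Y|+2\lambda a}\,2^{k-a}\le2^{-\eps a/4}.
\]
Now let $Y$ contain each position independently with probability $1/2-\eps/2$. By \eqref{eq:hoef} and averaging, for some stabilizer code $Y$ is unsafe with probability at most $\exp(-\eps^2a/8)+2^{-\eps a/4}$. For large $a$ this is at most $\beta/4$. We find such an \emph{inner code} by exhaustive search, in time independent of $n^*$.

Take $k$ copies of $\mathcal Q$, and for each $i\in[n^*]$ encode their $i$th qubits together in the inner code. The result has length $n=an^*$ and rate $\Omega(\eps)$. Let $\cE$ consist of the sets that are unsafe in at most $\beta n^*/2$ inner blocks, and let $\kappa=\beta\lambda/2\le\eps$. By monotonicity and \eqref{eq:cher}, the random set in the lemma lies outside $\cE$ with probability at most $\exp(-\beta n^*/12)$.

In each inner block, the decoder measures the syndrome and applies a Pauli operator with that syndrome which acts on as few unflagged positions as possible. It then undoes the inner encodings and decodes each copy of $\mathcal Q$. Let $E_0,F,E'$ and a Pauli error $M$ be as in Definition~\ref{def:robust}. Consider a block in which $E_0$ is safe and $F$ has at most $\lambda a$ elements. The error acts on at most $\lambda a$ unflagged positions of the block, and hence so does the correction. Since $E'\subseteq E_0\cup F$, their product acts on at most $2\lambda a$ positions outside $E_0$. It commutes with the stabilizer, so it is the identity. The other blocks number at most $\beta n^*/2+\kappa n/(\lambda a)=\beta n^*$, and each suffers a logical Pauli error. The copies of $\mathcal Q$ correct these errors.
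\end{proof}

\end{document}
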